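# Cutoff for zero-range processes with random rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zero-range process on the discrete torus of side $N$ in dimension $d\ge3$. A particle leaves a site $x$ holding $k$ particles at rate $\lambda_x g(k)$, with $g$ bounded and nondecreasing, and makes a step with a finite range law $p$, not necessarily symmetric. The rates $\lambda_x$ are i.i.d. with values in $[c,1]$. For almost every environment, we prove that the total variation mixing time divided by $N^d$ converges to an explicit function of the density of particles. This function is finite exactly below the critical density, so cutoff occurs in the whole subcritical phase. The homogeneous process is a particular case. For the process with unit rates and simple random walk jumps at density $r$, the mixing time is asymptotic to $(r+r^2/2)N^d/q$, where $q$ is the escape probability of the walk.

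## 1. Introduction

A site of a zero-range process with bounded rates cannot release particles faster than a fixed speed, however many it holds. When the speeds are random, the slowest sites limit the current, and there may be a critical density above which no equilibrium exists. On the infinite lattice the excess mass then escapes. This paper asks how long a large finite system needs to reach equilibrium. Our main result gives the answer to first order at every subcritical density, in dimension three or more: the distance to equilibrium falls abruptly from one to zero at an explicit multiple of the volume. At and above the critical density the time needed is of larger order than the volume.

The process is due to Spitzer [20], and its invariant measures were studied by Andjel [1]. Random rates and the resulting phase transition appear in Benjamini, Ferrari and Landim [5], Evans [8] and Krug and Ferrari [15]. Ferrari and Sisko [9] proved, in any dimension, that the maximal product measure dominates the weak limits of the process. Convergence to that measure in dimension one was obtained by Andjel, Ferrari, Guiol and Landim [2] and by Bahadoran, Mountford, Ravishankar and Saada [3]. These theorems give no rate. Grigorescu, Kang and Seppäläinen [11] found the order of the correction to the current in the totally asymmetric case. Barma and Jain [4] discussed the relaxation time of a finite one-dimensional system by non-rigorous methods.

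Sharp mixing times are known for homogeneous rates in two geometries. In dimension one the process with unit rates is an image of the exclusion process, for which Lacoin [16] proved cutoff on the circle. On the complete graph, cutoff was proved by Merle and Salez [18] for unit rates and by Hermon and Salez [14] for bounded monotone rates. These two papers are the closest to ours. The picture of a solid phase dissolving into a liquid one is theirs, and so is formula (2) below in the case $q=c=1$. On the torus, Morris [19] found the order of the spectral gap for unit rates (see also [13]), which bounds the mixing time by $O(N^{d+2})$. As far as we know, cutoff has not been proved for any zero-range process with bounded rates on a lattice of dimension greater than one, even without disorder.

The model, the theorems and the plan of the paper are in Section 2.

## 2. Results

Let $d\ge3$, $\mathbb T=(\mathbb Z/N\mathbb Z)^d$ and $V=N^d$. Let $p$ be a finite range probability on $\mathbb Z^d$, with $p(0)=0$, whose support generates the group $\mathbb Z^d$. Write $P(x,y)=p(y-x)$ for the induced kernel on $\mathbb T$. Let $q>0$ be the probability that the walk on $\mathbb Z^d$ with step law $p$ never returns to its starting point. Let $g:\mathbb N\to[0,1]$ be nondecreasing, with $0=g(0)<g(1)$ and $\lim g(k)=1$.

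Fix $c\in(0,1]$. For each $N$ the *environment* is a vector $\lambda\in[c,1]^{\mathbb T}$. We assume only that

$$\frac1V\sum_x\delta_{\lambda_x}\to\mathcal P\ \text{ weakly},\qquad c\in\operatorname{supp}\mathcal P .$$

This holds almost surely for the i.i.d. rates of [9]. It also holds for $\lambda\equiv1$, with $c=1$.

Put $w_x(k)=\lambda_xg(k)$ and $w_x(\eta)=w_x(\eta(x))$. The process lives on the set $\Omega_n$ of configurations $\eta\in\mathbb N^{\mathbb T}$ with $n$ particles. Its generator is

$$Lf(\eta)=\sum_{x,y}P(x,y)\,w_x(\eta)\,[f(\eta-\delta_x+\delta_y)-f(\eta)],$$

and its semigroup is denoted by $S(t)$. For $0<u<c$, let $\nu_u$ be the product measure whose marginals $\theta_{x,u}$ are determined by

$$w_x(k+1)\,\theta_{x,u}(k+1)=u\,\theta_{x,u}(k).\tag{1}$$

The invariant measure is $\pi=\nu_u(\,\cdot\mid\Omega_n)$, which does not depend on $u$. The mean of $\theta_{x,u}$ has the form $R(u/\lambda_x)$, and

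$$\rho_N(u):=\frac1V\sum_xR(u/\lambda_x)\ \longrightarrow\ \rho(u):=\int R(u/\lambda)\,\mathcal P(d\lambda).$$

The *critical density* is $\rho_c=\rho(c-)\in(0,\infty]$. Let $v:[0,\rho_c)\to[0,c)$ be the inverse of $\rho$, extended by $0$ to negative arguments. Define

$$T(r)=\frac1q\int_0^r\frac{ds}{c-v(s)}\quad\text{for }r<\rho_c,\qquad T(r)=\infty\quad\text{for }r\ge\rho_c.\tag{2}$$

The law $\theta_{x,u}$ increases stochastically with $u$, the function $w_x$ has mean $u$ under it, and the increments of $w_x$ are at most one. Hence $\rho(u')-\rho(u)\ge u'-u$ for $u'>u$. So $v$ is 1-Lipschitz, and $T(r)\to\infty$ as $r\uparrow\rho_c$.

With $\|\cdot\|$ the total variation distance, the mixing time is

$$t_{\rm mix}(a)=\inf\Big\{t:\max_{\eta\in\Omega_n}\|\delta_\eta S(t)-\pi\|\le a\Big\}.$$

Throughout, $n/V\to r\in(0,\infty)$ as $N\to\infty$.

**Theorem 1.**

(i) *If $r<\rho_c$, then $t_{\rm mix}(a)/N^d\to T(r)$ for every $a\in(0,1)$.*

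(ii) *If $r\ge\rho_c$, then $t_{\rm mix}(a)/N^d\to\infty$ for every $a\in(0,1)$.*

(iii) *If $r<\rho_c$ and $\max_x\eta(x)=o(N^d)$, then $\|\delta_\eta S(\delta N^d)-\pi\|\to0$ for every $\delta>0$.*

Thus the density above which mass escapes on $\mathbb Z^d$ is also the density at which the order of the mixing time changes. For $\lambda\equiv1$ and $g(k)=\mathbf 1\{k\ge1\}$ we have $\rho_c=\infty$ and $v(s)=s/(1+s)$, so $T(r)=(r+r^2/2)/q$. We do not determine the order of $t_{\rm mix}$ in case (ii), and dimensions one and two are not covered.

The second theorem describes the last stage of the relaxation. Write $\mathcal E(f)=-\pi[fLf]$.

**Theorem 2.** *Let $r<\rho_c$. There is a constant $C$ such that, for $N$ large:*

(i) *$\operatorname{Var}_\pi f\le CN^2\mathcal E(f)$ for all $f$.*

(ii) *If $\mu$ is a probability with $\mu\le e^s\pi$ pointwise, then $\|\mu S(t)-\pi\|\le1/N$ for all $t\ge C(s+N^2\log^7N)$.*

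**Sketch of proof.** A large pile at a slow site emits particles at rate about $c$. The rest of the system has some density $s$ and a nearly constant mean jump rate $v(s)$. After discounting the particles that return at once, the pile loses mass at rate $q(c-v(s))$. This explains (2). To treat arbitrary initial configurations we follow the maximum of the potential generated by the particles, and show that it decreases at least as fast as it does for a single pile.

The main difficulty comes after the piles have disappeared. Under the basic coupling, two discrepancies need a time of order $V$ to meet, which is too long to prove cutoff. The usual logarithmic Sobolev bound is also too weak, because the rates are bounded. We prove instead an entropy inequality whose main error term is the mass contained in high piles, and we show separately that high piles force a large Dirichlet form. Together these bound the spectral profile.

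In Section 3 we introduce the potential, state two propositions about it and deduce Theorem 1. Section 4 collects the random walk estimates. Section 5 contains the functional inequalities and the proof of Theorem 2. The propositions are proved in Section 6.

## 3. The potential of a configuration

From now on $N$ is large. Constants $C$ may depend on the model and on parameters fixed before $N$, but not on $N$ or on the initial state.

Let $p_t=e^{t(P-I)}$ and

$$G(x,y)=\int_0^\infty\Big(p_t(x,y)-\frac1V\Big)dt,\qquad Q(x)=\sum_y\eta(y)\,G(y,x).$$

We call $Q$ the *potential* of $\eta$, and write $Q_t$ for the potential of $\eta_t$. Put

$$\Delta f(x)=\sum_yP(y,x)f(y)-f(x),\qquad \bar w=\frac1V\sum_xw_x .$$

Since $(P-I)G=G(P-I)=V^{-1}-I$, where $V^{-1}$ stands for the constant matrix,

$$\Delta Q(x)=\frac nV-\eta(x),\qquad LQ(x)=\bar w-w_x.\tag{3}$$

Let $h=\lceil\log^2V\rceil$. The *liquid mass*, the *solid mass* and the set of *piles* of $\eta$ are

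$$\ell=\sum_x\eta(x)\wedge h,\qquad \sigma=\sum_x(\eta(x)-h)^+,\qquad \Gamma=\{x:\eta(x)\ge h\}.$$

We show in Section 4 that $G(0,0)=\max G\to1/q$ and that

$$\eta(x)G(0,0)-CV^{2/3}\le Q(x)\le\sigma G(0,0)+ChV^{2/3},\tag{4}$$

$$\|Q\|_4\le Cn,\qquad \max Q\le Cn^{3/4}(\max\eta)^{1/4}.\tag{5}$$

Norms on $\mathbb T$ refer to counting measure. We write $\mu_t$ for the law of $\eta_t$ and $H$ for relative entropy.

**Proposition 1.** *Let $r<\rho_c$, $m\in[0,r]$ and $\delta>0$. If the initial configurations satisfy $\max Q_0\le(m/q+o(1))V$, then*

$$H(\mu_t\mid\pi)\le V^{1-\kappa}\quad\text{at}\quad t=\big(T(r)-T(r-m)+\delta\big)V,$$

*where $\kappa=10^{-3}$.*

**Proposition 2.** *Put all the particles initially at a site $x_*=x_*(N)$ with $\lambda_{x_*}\to c$. Let $0<r'<\min(r,\rho_c)$ and $0<A<T(r')$. Then*

$$\mathbb P\big(Q_{AV}(x_*)\ge(r-r')V/2q\big)\to1 .$$

*Proof of Theorem 1.* Every configuration satisfies the hypothesis of Proposition 1 with $m=r$. By (5), those of item (iii) satisfy it with $m=0$.

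Let $t$ be the time given by the proposition, $f=d\mu_t/d\pi$ and $s=V^{1-\kappa/2}$. Since $\mu_t[(\log f)^+]\le H(\mu_t|\pi)+1$, we have $\mu_t(f>e^s)\to0$. So $\mu_t$ is at distance $o(1)$ from a probability bounded by $2e^s\pi$. By Theorem 2, a further time $o(V)$ brings it within $o(1)$ of $\pi$. This proves (iii) and the upper bound in (i).

Since $c\in\operatorname{supp}\mathcal P$, there are sets $B_N\subset\mathbb T$ with $|B_N|\to\infty$ and $\max_{B_N}\lambda\to c$. By (5), some $x_*\in B_N$ satisfies

$$\pi[Q(x_*)^4]\le Cn^4/|B_N|=o(V^4).$$

Proposition 2 then shows that the worst distance to $\pi$ at time $AV$ tends to one. Letting $A\uparrow T(r')$ and $r'\uparrow\min(r,\rho_c)$ gives (ii) and the lower bound in (i). $\square$

## 4. Random walk on the torus

For $\phi:\mathbb T\to\mathbb R$, let $\bar\phi$ be its average and

$$\mathcal E_P(\phi)=\tfrac12\sum_{x,y}P(x,y)(\phi_y-\phi_x)^2 .$$

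**Lemma 1.**

(a) *$|p_t(x,y)-1/V|\le C(1+t)^{-3/2}$.*

(b) *The rows and columns of $G$ have $\ell^4$ norm at most $C$ and $\ell^1$ norm at most $CV^{2/3}$. Moreover $G\ge-CV^{-1/3}$.*

(c) *$G(0,0)\to1/q$, and $G(x,y)\le G(0,0)-1/C$ for $x\ne y$.*

(d) *For all $\phi$ and all $\alpha\ge0$,*

$$\sum_x(\phi_x-\bar\phi)^2\le CN^2\mathcal E_P(\phi),\qquad \sum_x\alpha_x(\phi_x-\bar\phi)^2\le C\|\alpha\|_{4/3}\,\mathcal E_P(\phi).$$

*Proof.* The support of $p$ generates $\mathbb Z^d$, so $\operatorname{Re}(1-\hat p(\xi))\ge|\xi|^2/C$ on $[-\pi,\pi]^d$. This gives the first inequality in (d). By Fourier inversion it also gives

$$|p_t(x,y)-1/V|\le V^{-1}\sum_{k\in\mathbb Z^d\setminus\{0\}}e^{-t|k|^2/CN^2}\le Ct^{-d/2},$$

and (a) follows.

A row or column of $p_t-1/V$ therefore has $\ell^1$ norm at most $\min(2,CVt^{-3/2})$. By interpolation, its $\ell^4$ norm is at most $C(1+t)^{-9/8}$. Its entries are at least $-\min(1/V,Ct^{-3/2})$. Integrating in $t$ proves (b).

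By (a), the times $t\ge t_0$ contribute $O(t_0^{-1/2})$ to $G$, uniformly in $N$. Hence, for fixed $x$, $G(0,x)$ converges to the Green function $G_\infty(0,x)$ of the walk on $\mathbb Z^d$. For the same reason, $G(0,x)$ is uniformly small when $x$ is far from the origin. Now $G_\infty(0,x)$ equals $1/q$ times the probability of hitting $x$. For $x\neq0$ this probability is less than one, since otherwise $G_\infty(0,kx)=1/q$ for all $k\ge1$. This proves (c).

Let $G^s$ be the Green function of the symmetrized kernel; it also satisfies (b). The best constant in the second inequality of (d) is the norm of $\alpha^{1/2}G^s\alpha^{1/2}$, where $\alpha$ acts by multiplication. This is the spectral radius of $G^s\alpha$. It is at most $\max_x\sum_y|G^s(x,y)|\alpha_y\le C\|\alpha\|_{4/3}$. $\square$

Inequalities (4) and (5) follow from (b) and (c). For the last one, use Hölder's inequality and $\|\eta\|_{4/3}\le n^{3/4}(\max\eta)^{1/4}$.

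## 5. Comparison with the complete graph

Let $\bar L$ and $\bar{\mathcal E}$ be the generator and the Dirichlet form obtained when $P(x,y)$ is replaced by $1/V$. This dynamics is reversible for $\pi$.

For $\zeta\in\Omega_{n-1}$, the number $w_x(\zeta+\delta_x)\pi(\zeta+\delta_x)$ does not depend on $x$. So both Dirichlet forms are mixtures, with the same weights, of one-particle forms of the functions $x\mapsto f(\zeta+\delta_x)$. This observation is from [13]. With Lemma 1(d) it gives

$$\bar{\mathcal E}\le CN^2\mathcal E\le CV^{2/3}\mathcal E.\tag{6}$$

For a probability $\mu=f\pi$, define measures on $\Omega_{n-1}$ by

$$\mu^x(\zeta)=w_x(\zeta+\delta_x)\,\mu(\zeta+\delta_x),$$

and put $\phi_x(\zeta)=\sqrt{\mu^x(\zeta)}$. Then

$$\mathcal D(\mu):=\mathcal E(\sqrt f)=\sum_\zeta\mathcal E_P(\phi(\zeta)),\qquad \bar{\mathcal D}(\mu):=\bar{\mathcal E}(\sqrt f)=\sum_\zeta\sum_x(\phi_x(\zeta)-\bar\phi(\zeta))^2 .$$

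We will often use the identity $\sum_\zeta\mu^x(\zeta)F(\zeta+\delta_x)=\mu[w_xF]$.

If $u$ stays in a compact subset of $(0,c)$, then by (1) there is $\omega<1$ such that every $\theta=\theta_{x,u}$ satisfies

$$\theta(0)\ge1/C,\qquad u^{k-j}\le\theta(k)/\theta(j)\le C\omega^{k-j}\quad(j\le k).\tag{7}$$

The next two lemmas hold for any number of particles.

**Lemma 2.** *Let $B\subset\mathbb T$ be nonempty, let $|\varphi_x(k)|\le1$, and put*

$$\psi(\eta)=\sum_{x\in B}\big[\bar w(\eta)\,\varphi_x(\eta(x))-w_x(\eta)\,\varphi_x(\eta(x)-1)\big].$$

*Then $\mu[\psi^2]\le C|B|\,(\bar{\mathcal D}(\mu)+1)$ for every probability $\mu$.*

*Proof.* Write $\psi_x=\psi(\zeta+\delta_x)$. Adding a particle changes $\psi$ by at most $5$, so $|\psi_x-\psi_y|\le10$. Expand one of the two factors in $\psi^2$. Up to an error of at most $2\mu[|\psi|]$, which comes from the terms $y=x$,

$$\mu[\psi^2]=\sum_\zeta\sum_{x\in B}\frac1V\sum_y\varphi_x(\zeta(x))\,\big(\phi_y^2\psi_y-\phi_x^2\psi_x\big).$$

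Now use

$$\phi_y^2\psi_y-\phi_x^2\psi_x=(\phi_y-\phi_x)(\phi_y\psi_y+\phi_x\psi_x)+\phi_x\phi_y(\psi_y-\psi_x).$$

We have $\sum_\zeta\phi_x^2\le1$ and $\sum_\zeta\phi_x^2\psi_x^2\le\mu[\psi^2]$. The Cauchy–Schwarz inequality gives

$$\mu[\psi^2]\le\big(8|B|\,\bar{\mathcal D}(\mu)\,\mu[\psi^2]\big)^{1/2}+10|B|+2\mu[\psi^2]^{1/2},$$

which implies the claim. $\square$

The following lemma says that the liquid mass determines the mean jump rate.

**Lemma 3.** *For $u$ in a compact subset of $(0,c)$ there is a function $\mathrm{err}_u(\eta)\ge0$ such that, for either sign,*

$$(\bar w-u)^\pm\le C\big(\ell/V-\rho_N(u)\big)^\pm+\mathrm{err}_u,$$

*and $\mu[\mathrm{err}_u^2]\le Ch^2(\bar{\mathcal D}(\mu)+1)/V$ for every $\mu$.*

*Proof.* Let $\theta=\theta_{x,u}$ and $b_x=\sum_j\theta(j)(j\wedge h)$. Define

$$\varphi_x(k)=\frac1{u\,\theta(k)}\sum_{j>k}\theta(j)\,(j\wedge h-b_x).$$

By (1), $w_x(k)\varphi_x(k-1)-u\varphi_x(k)=k\wedge h-b_x$. By (7), $\varphi_x\le Ch$.

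The sum defining $\varphi_x(k)$ is the covariance under $\theta$ of the nondecreasing functions $j\wedge h$ and $\mathbf 1\{j>k\}$. It is therefore at least $\theta(0)\theta(k+1)$, and so $\varphi_x\ge1/C$.

The function $\psi$ built from these $\varphi_x$, with $B=\mathbb T$, satisfies

$$(\bar w-u)\sum_x\varphi_x(\eta(x))=\ell-\sum_xb_x+\psi .$$

By (7), $|\sum_xb_x-V\rho_N(u)|\le1$. Take $\mathrm{err}_u=C(|\psi|+1)/V$ and apply Lemma 2 to $\varphi_x/Ch$. $\square$

In the rest of this section $r<\rho_c$. Define $v_N$ by $\rho_N(v_N)=n/V$, so that $v_N\to v(r)\in(0,c)$. Since $\ell=n-\sigma$, Lemma 3 gives

$$(\bar w-v_N)^+\le\mathrm{err}_{v_N},\qquad |\bar w-v_N|\le C\sigma/V+\mathrm{err}_{v_N}.\tag{8}$$

The first inequality also holds on $\Omega_{n-1}$.

To estimate the entropy we reveal the sites one at a time, as in the martingale method of Lu and Yau [17]. The sites not yet revealed act as a reservoir.

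**Lemma 4.** *For every probability $\mu$ on $\Omega_n$,*

$$H(\mu\mid\pi)\le Ch^3(\bar{\mathcal D}(\mu)+1)+Ch\,\mu[\sigma].$$

*Proof.* We start with a single site. Let $\theta=\theta_{x,v_N}$, let $m$ be a finitely supported probability on $\mathbb N$, and put $F=\sqrt{m/\theta}$. Define

$$\mathcal B(m)=\sum_k\Big(\sqrt{w_x(k+1)m(k+1)}-\sqrt{v_Nm(k)}\Big)^2=v_N\sum_k\theta(k)(F(k+1)-F(k))^2 .$$

We claim that

$$H(m\mid\theta)\le Ch\,\mathcal B(m)+C\sum_km(k)(k-h)^+.\tag{9}$$

By Cauchy–Schwarz,

$$(F(k)-F(0))^2\le C\sum_{j<k}\omega^{-(k-j)/2}(F(j+1)-F(j))^2 .$$

With (7) this yields $\operatorname{Var}_\theta F\le C\mathcal B(m)$.

Let $\tilde m$ and $\tilde\theta$ be the images of $m$ and $\theta$ under $k\mapsto k\wedge(h+1)$. By the chain rule and (7), $H(m|\theta)-H(\tilde m|\tilde\theta)$ is at most the last term in (9). For any two probabilities on a finite set, Theorem A.1 of [7] gives

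$$H(\tilde m\mid\tilde\theta)\le\big(2+\log(1/\min\tilde\theta)\big)\operatorname{Var}_{\tilde\theta}\sqrt{\tilde m/\tilde\theta}.$$

The first factor is at most $Ch$ by (7). The variance equals $1-(\sum\sqrt{\tilde m\tilde\theta})^2$, which is at most $1-(\sum\sqrt{m\theta})^2=\operatorname{Var}_\theta F$. This proves (9).

For finite measures write $\mathsf h^2(a,b)=\sum(\sqrt a-\sqrt b)^2$. This quantity is jointly convex and decreases when marginals are taken. Label the sites $1,\dots,V$, and denote by $[a]_i$ the marginal of $a$ on the first $i$ sites.

Apply the chain rule to $H(\mu|\nu_{v_N})$, and then (9) to the law of $\eta(i)$ given $\eta(1),\dots,\eta(i-1)$. We obtain

$$H(\mu\mid\pi)\le H(\mu\mid\nu_{v_N})\le Ch\sum_{i=1}^V\mathsf h^2\big([\mu^i]_i,\,v_N[\mu]_i\big)+C\mu[\sigma].\tag{10}$$

The term $i=V$ of the sum is at most $2$. For $i<V$, let $B=\{i+1,\dots,V\}$ and $\bar w_B=|B|^{-1}\sum_{y\in B}w_y$. For $y\in B$ we have $[\mu^y]_i=[w_y\mu]_i$. Hence the $i$-th term is at most

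$$\frac2{|B|}\sum_{y\in B}\mathsf h^2(\mu^i,\mu^y)+2\mu\big[(\sqrt{\bar w_B}-\sqrt{v_N})^2\big].$$

Put $d_x=\sum_\zeta(\phi_x-\bar\phi)^2$, so that $\sum_xd_x=\bar{\mathcal D}(\mu)$ and $\mathsf h^2(\mu^i,\mu^y)\le2d_i+2d_y$. Lemma 2 with $\varphi\equiv1$ gives $\mu[(\bar w_B-\bar w)^2]\le C(\bar{\mathcal D}(\mu)+1)/|B|$. So the $i$-th term is at most

$$4d_i+\frac{C(\bar{\mathcal D}(\mu)+1)}{V-i}+C\mu[(\bar w-v_N)^2].$$

By (8) and $\sigma\le CV$,

$$V\mu[(\bar w-v_N)^2]\le C\mu[\sigma]+Ch^2(\bar{\mathcal D}(\mu)+1).$$

Sum over $i$ and substitute in (10). $\square$

The next bound involves the Dirichlet form of the torus, and does not lose the factor $N^2$ of (6).

**Lemma 5.** *For every probability $\mu$ on $\Omega_n$, $\ \mu[|\Gamma|^{1/4}]\le C\mathcal D(\mu)+V^{-1/2}$.*

*Proof.* Fix $u\in(v(r),c)$. Choose $\beta>0$ and $k_0$ such that $cg(k_0)\ge e^{3\beta}u+\beta$. For any configuration $\eta$ put

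$$\chi_x=e^{-\beta(h-\eta(x))^+},\qquad \alpha_x(\eta)=\frac{\chi_x}{\max(1,\|\chi\|_{4/3})}.$$

Then $\|\alpha\|_{4/3}\le1$ and $\|\alpha\|_1\le V^{1/4}$. Removing a particle multiplies each $\alpha_x$ by a factor in $[e^{-\beta},e^\beta]$. If $\Gamma\neq\emptyset$, then $1\le\|\chi\|_{4/3}\le\|\chi\|_1^{3/4}$, and therefore $\|\alpha\|_1\ge|\Gamma|^{1/4}$.

We have $\phi_x^2\le e^\beta\bar\phi^2+C(\phi_x-\bar\phi)^2$ and $\bar\phi^2\le V^{-1}\sum_y\phi_y^2$. Multiply the first inequality by $\alpha_x(\zeta)$, sum over $x$ and $\zeta$, and use Lemma 1(d). The result is

$$\mu\Big[\sum_x\alpha_x\,(w_x-e^{3\beta}\bar w)\Big]\le C\mathcal D(\mu).$$

On $\{\bar w\le u\}$, the sites with $\eta(x)\ge k_0$ have $w_x-e^{3\beta}\bar w\ge\beta$, and the other sites have $\alpha_x\le Ce^{-\beta h}$. So the sum is at least $\beta\|\alpha\|_1-CVe^{-\beta h}$ on this event. On the complement it is at least $\beta\|\alpha\|_1-CV^{1/4}$. Finally, by (8) and (6),

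$$V^{1/4}\mu(\bar w>u)\le Ch^2\big(V^{-1/12}\mathcal D(\mu)+V^{-3/4}\big).$$

These bounds give the lemma. $\square$

*Proof of Theorem 2 (i).* By (6), it is enough to show that the spectral gap $\gamma$ of $\bar L$ is at least $1/C$. We use a Bochner identity, in the spirit of [6].

Let $\bar Lf=-\gamma f$ with $f$ nonconstant. On $\Omega_{n-1}$ define

$$f_x(\zeta)=f(\zeta+\delta_x),\qquad e_x=f_x-\frac1V\sum_yf_y,\qquad D_x(\zeta)=w_x(\zeta(x)+1)-w_x(\zeta(x)).$$

Evaluating the eigenvalue equation at $\zeta+\delta_x$ gives $-\gamma f_x=\bar Lf_x-D_xe_x$. Multiply by $e_x$, sum over $x$, and integrate against the invariant measure $\pi'$ on $\Omega_{n-1}$. Since $\sum_xe_x=0$,

$$\gamma\sum_x\pi'[e_x^2]=\sum_x\big(\bar{\mathcal E}(e_x)+\pi'[D_xe_x^2]\big).$$

Suppose that $\gamma\to0$ along a subsequence. Note that $D_x\ge cg(1)$ when $\zeta(x)=0$. So for some $x$, the probability $\mu$ proportional to $e_x^2\pi'$ satisfies $\bar{\mathcal D}(\mu)\to0$ and $m(0)\to0$, where $m$ is its marginal at $x$.

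For this $\mu$, the triangle inequality in $\ell^2$ on the set of configurations with $k$ particles at $x$ gives

$$\sqrt{w_x(k+1)m(k+1)}\le\sqrt{m(k)+1/V}+\sqrt{\bar{\mathcal D}(\mu)}.$$

By induction $m(k)\to0$ for each $k$, and so $\liminf\mu[w_x]\ge c$. The same inequality on the whole space gives $\sqrt{\mu[w_x]}\le\sqrt{\mu[\bar w]}+o(1)$. But $\mu[\bar w]\le v(r)+o(1)$ by (8). This contradicts $v(r)<c$. $\square$

*Proof of Theorem 2 (ii).* We first show that there is $C_0$ with the following property. If $F\ge0$, $\pi[F^2]=1$ and $\pi(F>0)\le e^{-s}$ with $s\ge C_0h^3$, then

$$\mathcal E(F)\ge\frac1{C_0}\min\Big(1,\frac s{h^3N^2}\Big).\tag{11}$$

We may assume $\mathcal E(F)<1/C_0$. For $C_0$ large, Lemma 5 then shows that $F'=F\,\mathbf 1\{\Gamma=\emptyset\}$ satisfies $\pi[F'^2]\ge1/2$.

Consider a transition between $\eta$ without piles and $\eta'$ with piles. We have $F(\eta)^2\le2(F(\eta)-F(\eta'))^2+2F(\eta')^2$. Under $\bar L$, the total rate of jumps from $\eta'$ to configurations without piles is at most one. Hence $\bar{\mathcal E}(F')\le2\bar{\mathcal E}(F)+2$.

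The probability proportional to $F'^2\pi$ has no solid mass. Its relative entropy is at least $s$, because of the size of its support. Lemma 4 and (6) give $s\le Ch^3(N^2\mathcal E(F)+1)$, and (11) follows.

We conclude with the spectral profile argument of [10]. Let $f_t$ be the density of $\mu S(t)$, and put $I=\pi[f_t^2]$ and $s(t)=\log(I/4)$. Then $I'=-2\mathcal E(f_t)$. The function $F=(f_t-I/4)^+$ satisfies

$$\pi(F>0)\le4/I,\qquad \pi[F^2]\ge I/2,\qquad \mathcal E(F)\le\mathcal E(f_t).$$

By (11), as long as $s(t)\ge C_0h^3$,

$$s'(t)\le-C_0^{-1}\min\big(1,\,s(t)/(h^3N^2)\big).$$

Initially $s(0)\le\min(s,CV)$, since $\min\pi\ge e^{-CV}$. So $s(t)$ falls below $C_0h^3$ within time $C(s+N^2h^3\log V)$. By item (i), a further time $CN^2h^3$ makes $\operatorname{Var}_\pi f_t\le N^{-2}$. $\square$

## 6. Evolution of the piles

We begin with estimates valid at any density. The entropy production inequality $\frac d{dt}H(\mu_t|\pi)\le-2\mathcal D(\mu_t)$ does not require reversibility. Using it as in [12], together with $H(\mu_0|\pi)\le CV$, we get

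$$\int_0^\infty\mathcal D(\mu_t)\,dt\le CV.\tag{12}$$

Fix $A>0$, $r'<\rho_c$ and a small $\varepsilon>0$. Apply Lemma 3 to the points $u$ of a fine finite grid in $(0,c)$, and let $\mathrm{err}$ be the sum of the corresponding functions $\mathrm{err}_u$. Since $\rho_N\to\rho$ and $\rho$ is strictly increasing, for all $s\le r'$ we have

$$\begin{aligned}\ell\le sV&\ \Longrightarrow\ \bar w\le v(s)+\varepsilon+\mathrm{err},\\ \ell\ge sV&\ \Longrightarrow\ \bar w\ge v(s)-\varepsilon-\mathrm{err}.\end{aligned}\tag{13}$$

By (6), (12) and Cauchy–Schwarz,

$$\mathbb E\int_0^{AV}\mathrm{err}(\eta_t)\,dt\le ChV^{5/6}.$$

By (3), we can write $Q_t(x)=Y_t(x)+M_t(x)$, where

$$Y_t(x)=Q_0(x)+\int_0^t(\bar w-w_x)(\eta_s)\,ds$$

is 1-Lipschitz in $t$, and $M_t(x)$ is a martingale. Its jumps are bounded by $C$. Its predictable quadratic variation is at most $2t\,\mathcal E_P(G(\cdot,x))=2t\,G(0,0)$.

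By Bernstein's inequality for martingales and Markov's inequality, the event

$$\mathcal G=\Big\{\sup_{t\le AV}\max_x|M_t(x)|\le V^{2/3},\quad\int_0^{AV}\mathrm{err}(\eta_t)\,dt\le V^{0.95}\Big\}$$

has probability at least $1-V^{-1/10}$, for every initial configuration.

*Proof of Proposition 1.* Take $r'\in(r,\rho_c)$, $A=T(r)+\delta$ and $\gamma=1/100$. Put

$$t_1=\big(T(r)-T(r-m)+\delta/2\big)V,\qquad t_2=t_1+\delta V/2 .$$

The first two steps are pathwise arguments on $\mathcal G$.

*Step 1: a barrier.* Let $B$ be the set of sites $x$ such that $Y_t(x)>V^{1-\gamma}$ for some $t\le AV$. Each of them has $Q_t(x)\ge V^{1-\gamma}/2$ at some point of a time grid of mesh $V^{1-\gamma}/4$. The grid has at most $CV^\gamma$ points. By (5), each point accounts for at most $CV^{4\gamma}$ sites. So $|B|\le CV^{5\gamma}$.

By Lemma 1(a), the walk with generator $\Delta$ is outside $B$ at time $C|B|$ with probability at least $1/2$, wherever it starts. Its mean exit time from $B$ is thus at most $CV^{5\gamma}$. Let $b(x)$ be $3V^{2/3}$ times the mean exit time from $x$. Then

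$$0\le b\le V^{1-\gamma},\qquad b=0\text{ outside }B,\qquad\Delta b=-3V^{2/3}\text{ on }B.$$

*Step 2: decrease of the maximum.* Define

$$z(t)=\max_x\,\big(Y_t(x)-b(x)\big),\qquad y(t)=r-qz(t)/V .$$

Suppose that $z(t)>V^{1-\gamma}$, and let $x$ attain the maximum. Then $x\in B$. By (3),

$$0\ge\Delta(Y_t-b)(x)=\frac nV-\eta_t(x)-\Delta M_t(x)+3V^{2/3}.$$

So $\eta_t(x)\ge V^{2/3}$, and therefore $w_x\ge c-o(1)$. Moreover, the upper bound in (4) gives $\ell/V\le y(t)+o(1)$.

For almost every $t$, the derivative of $z$ equals that of $Y_t(x)$ at any maximizer $x$. By (13), for almost every $t$ with $z(t)>V^{1-\gamma}$,

$$z'\le-(c-v(y))+2\varepsilon+\mathrm{err}.\tag{14}$$

At such times $y<r$, so $c-v(y)\ge c-v(r)>0$. Thus (14) implies

$$V\frac d{dt}T(y)\ge1-C_1(\varepsilon+\mathrm{err}),$$

with $C_1$ independent of $\varepsilon$. Also $y(0)\ge r-m-o(1)$. If $z>V^{1-\gamma}$ held on all of $[0,t_1]$, we would get

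$$T(r)\ge T(r-m)+(1-C_1\varepsilon)\,t_1/V-o(1),$$

which is false for small $\varepsilon$. So $z\le V^{1-\gamma}$ at some time in $[0,t_1]$.

After that time, (14) gives $z'\le\mathrm{err}$ whenever $z>V^{1-\gamma}$. Hence $z\le2V^{1-\gamma}$ on $[t_1,t_2]$. By the lower bound in (4),

$$\max_x\eta_t(x)\le CV^{1-\gamma}\qquad\text{for }t\in[t_1,t_2],\text{ on }\mathcal G.$$

*Step 3: the entropy.* By (12), there is a deterministic $t\in[t_1,t_2]$ with $\mathcal D(\mu_t)\le C$. Lemma 5 gives $\mu_t(|\Gamma|>V^{\gamma/2})\le CV^{-\gamma/8}$. Since $\sigma\le\min(n,|\Gamma|\max\eta)$,

$$\mu_t[\sigma]\le CV^{1-\gamma/2}+n\big(CV^{-\gamma/8}+V^{-1/10}\big)\le CV^{1-\gamma/8}.$$

Lemma 4 and (6) now give $H(\mu_t|\pi)\le V^{1-\gamma/10}$. The entropy is nonincreasing, so the same bound holds at time $t_2$. $\square$

For the lower bound we must rule out the formation of new piles. As in [9], we dominate the process by placing infinitely many particles at a slow site.

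**Lemma 6.** *In the setting of Proposition 2, $\ \sup_{t\le AV}\mathbb P(\Gamma(\eta_t)\not\subset\{x_*\})\to0$.*

*Proof.* Write $\lambda_*=\lambda_{x_*}$. Consider the process on $\mathbb T\setminus\{x_*\}$, initially empty, in which $x_*$ emits particles at rate $\lambda_*$ and absorbs those that reach it. Since $g$ is nondecreasing, the basic coupling shows that it dominates $\eta_t$ outside $x_*$. Let $m_t$ be its law.

For $x\ne x_*$, define operators on measures by

$$\mathsf A_xm(\eta)=w_x(\eta(x)+1)\,m(\eta+\delta_x),\qquad \mathsf C_xm(\eta)=m(\eta-\delta_x)\,\mathbf 1\{\eta(x)\ge1\}.$$

Put $\mathsf A_{x_*}=\lambda_*I$ and $\mathsf C_{x_*}=I$. The forward equation is $\partial_tm_t=L^*m_t$, where

$$L^*=\sum_{y,z}P(y,z)(\mathsf C_z-\mathsf C_y)\mathsf A_y .$$

The operators $\mathsf A_x$ commute with each other, and with $\mathsf C_y$ for $y\ne x$. For $x\neq x_*$, the commutator $\mathsf A_x\mathsf C_x-\mathsf C_x\mathsf A_x$ is multiplication by $D_x=w_x(\eta(x)+1)-w_x(\eta(x))\in[0,1]$. Hence

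$$\mathsf A_xL^*=L^*\mathsf A_x+D_x\Big(\sum_yP(y,x)\mathsf A_y-\mathsf A_x\Big).\tag{15}$$

Define

$$a(x)=\frac{G(0,0)-G(x_*,x)}{2\max|G|},\qquad u_t(x)=\lambda_*\big(1-e^{-Kt/V}a(x)\big).$$

Then $u_t(x_*)=\lambda_*$. Outside $x_*$ we have $1/C\le a\le1$ by Lemma 1(c), and $\Delta a=-1/(2V\max|G|)$. So for a large constant $K$,

$$\partial_tu_t\ge\Delta u_t\ge0\quad\text{outside }x_* .$$

Let $e_t(x)=u_t(x)m_t-\mathsf A_xm_t$. This vanishes at $x_*$ and is nonnegative at time zero. By (15), for $x\ne x_*$,

$$\partial_te_t(x)=L^*e_t(x)+D_x\Delta e_t(x)+\big(\partial_tu_t(x)-D_x\Delta u_t(x)\big)m_t .$$

The linear part is a bounded operator on $\ell^1$ with nonnegative off-diagonal entries, and the last term is nonnegative. Therefore $e_t\ge0$ for all $t$.

Summing over the other coordinates gives

$$w_x(k+1)\,m_t(\eta(x)=k+1)\le u_t(x)\,m_t(\eta(x)=k).$$

For $t\le AV$ and $x\ne x_*$ we have $u_t(x)\le c-1/C$, because $\lambda_*\to c$. Hence $m_t(\eta(x)\ge h)\le Ce^{-h/C}$. Summing over $x$ completes the proof. $\square$

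*Proof of Proposition 2.* Put $y(t)=r-qY_t(x_*)/V$, so that $y(0)=o(1)$. Let $\iota_t$ be the indicator of $\{\Gamma(\eta_t)\not\subset\{x_*\}\}$. By Lemma 6, $\int_0^{AV}\iota_t\,dt=o(V)$ in probability.

We work on $\mathcal G$. When $\iota_t=0$ we have $\sigma\le\eta_t(x_*)$, so the lower bound in (4) gives $\ell/V\ge y(t)-o(1)$. By (13) and $w_{x_*}\le c+o(1)$, as long as $y\le r'$,

$$Vy'=q(w_{x_*}-\bar w)\le q\big(c-v(y)+2\varepsilon+\mathrm{err}+\iota_t\big).$$

Consequently

$$V\frac d{dt}T(y)\le1+C_1(\varepsilon+\mathrm{err}+\iota_t),$$

with $C_1$ independent of $\varepsilon$. Choose $\varepsilon$ so that $(1+C_1\varepsilon)A<T(r')$. Then, with probability tending to one, $y$ does not reach $r'$ during $[0,AV]$. On that event,

$$Q_{AV}(x_*)\ge(r-r')V/q-V^{2/3},$$

which proves the proposition. $\square$
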